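\documentclass[a4paper,12pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{mainthmprec}{Main Theorem (precise version)}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{exmpl}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bn}{\bar{\mathfrak{n}}}
\newcommand{\cB}{\mathcal{B}}
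\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bF}{\bar{\mathcal{F}}}
\newcommand{\tF}{\tilde{\mathcal{F}}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\FP}{\mathit{FP}}
\newcommand{\uF}{\underline{F}}
\newcommand{\uFP}{\underline{\mathit{FP}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}

\title{The finiteness lengths of\\ solvable $S$-arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine the classical and the Bredon-finiteness length of every solvable
$S$-arithmetic group over a number field, and more generally of every virtually
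solvable subgroup of $\GL_r(\Z[1/s])$. The answer is a convexity condition on the
weights of the homology of a nilpotent Lie algebra.

\noindent
The proof also computes $\Sigma$-invariants and confirms Witzel's conjecture on
those of Borel groups.
\end{abstract}

Solvable groups of matrices over $\Z[1/p]$ can have any finiteness length, as Abels's
groups of triangular matrices show \cite{AB87}. By changing the conditions on the
diagonal, Witzel \cite{Wit13} obtained, for odd $p$ and $0<m\le n$, groups of classical
finiteness length $n-1$ and Bredon-finiteness length $m-1$. In this article we compute
both lengths for all solvable groups of matrices over $\Z[1/s]$, where $s$ is any
positive integer.

A group is \emph{of type $F_n$} if it acts freely on a contractible CW complex with
cocompact $n$-skeleton. It is \emph{of type $\uF_n$} if it acts rigidly on a CW complex
with finite stabilizers and cocompact $n$-skeleton so that all finite subgroups have
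contractible fixed point sets. The homological counterparts are written $\FP_n$ and
$\uFP_n$. The suprema of the $n$ for which these two hold are the \emph{classical} and
the \emph{Bredon-finiteness length}.

To a virtually solvable group $\Gamma\le\GL_r(\Z[1/s])$ we will attach nilpotent
$p$-adic Lie algebras $\fn_p$, $p\mid s$, graded by the dual of a real vector space $V$.
Let $\cW_j\subseteq V^*$ be the finite set of weights that occur in the homology groups
$H_j(\fn_p)$.

\begin{mainthm}
A virtually solvable group $\Gamma\le\GL_r(\Z[1/s])$ is of type $F_n$ if and only if it
is of type $\FP_n$, if and only if there is no relation
\[
\lambda+t_1\alpha_1+\dots+t_k\alpha_k=0,\qquad
\lambda\in\cW_j,\quad \alpha_i\in\cW_1,\quad t_i>0,
\]
with $j\ge1$, $k\ge0$ and $j+k\le n$. It is of type $\uF_n$ if and only if it is of type
$\uFP_n$, if and only if the centralizer of every finite subgroup satisfies this
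condition.
\end{mainthm}

Several cases were known. For $S$-arithmetic groups and $n=2$ the condition is Abels's
criterion for finite presentability \cite{Abe87}, see also \cite{CT17}. The classical
statement for metabelian groups is due to {\AA}berg \cite{Abg86}, and the
$\Sigma$-invariants of these groups were found by Meinert \cite{Mei96}. Necessary
conditions for general $n$ are given in \cite{BG82,Abg86}, and Tiemeyer \cite{Tie97}
reduced the $S$-arithmetic problem to one about $p$-adic groups. The work closest to
\cite{Wit13} is that of Schesler \cite{Sch22}. He found the $\Sigma$-invariants of Borel
groups over $\Z[1/s]$, and with them the classical finiteness length of all subgroups
containing the unipotent radical, for classical types and large primes. We remove both
restrictions, which proves a conjecture of Witzel recorded in \cite{Sch22}. We also
settle the two points left open in \cite{Wit13}, namely the prime $2$ and the property
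$\uF_{m-1}$, and prove a conjecture of Kochloukova, Mart\'inez-P\'erez and Nucinkis
\cite{KMN11} for the groups considered here.

Section~\ref{sec:precise} contains the definitions and examples. In
Section~\ref{sec:spaces} we construct spaces that take the place of the Bruhat--Tits
building, and Section~\ref{sec:polyhedra} proves the main estimate on their homology.
Classical finiteness properties are treated in Section~\ref{sec:classical} and
Bredon-finiteness properties in Section~\ref{sec:bredon}. Appendix~\ref{sec:lazard}
derives a comparison of group and Lie algebra homology from Lazard's theorem.

\section{Precise statement of Main Theorem}\label{sec:precise}

Let $\Gamma\le\GL_r(\Z[1/s])$ be virtually solvable and let $S$ be the set of primes
dividing $s$. Choose a solvable normal subgroup $\Gamma_0$ of finite index whose Zariski
closure $\bG$ is connected, and write $\bG=\bU\rtimes\bT$ with $\bU$ unipotent and $\bT$
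a torus over $\Q$. Put
\[
\Delta=\Gamma_0\cap\bU(\Q),\qquad Q=\Gamma_0/\Delta\le\bT(\Q),\qquad V=Q\otimes\R .
\]
The eigenvalues of elements of $\Gamma_0$ are $S$-units of a fixed number field, so $Q$
is finitely generated. If $\bT$ acts on a finite-dimensional $\Q_p$-vector space with
eigencharacters $\theta\colon Q\to\bar\Q_p^\times$, we call the forms
$\nu_p\circ\theta\in V^*$ the \emph{weights} of that space. Here $\nu_p$ is the $p$-adic
valuation. Shrinking $\Gamma_0$, we assume that $Q$ is torsion free and that the weights
of $\fu_p=\Lie(\bU)\otimes\Q_p$ are integral on $Q$ for all $p\in S$.

Let $\Delta_p$ be the closure of $\Delta$ in $\bU(\Q_p)$ and set
\[
\fn_p=\{x\in\fu_p\mid \exp(\Q_px)\subseteq\Delta_p\}.
\]
This is a $\bT$-invariant ideal (Lemma~\ref{lem:structure}). For $j\ge1$ let $\cW_j$ be
the set of weights of the spaces $H_j(\fn_p;\Q_p)$, $p\in S$. An \emph{$n$-set} is a set
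\[
\{\lambda,\alpha_1,\dots,\alpha_k\}\quad\text{with}\quad
\lambda\in\cW_j,\quad\alpha_i\in\cW_1,\quad j\ge1,\quad k\ge0,\quad j+k\le n .
\]
Nonempty subsets of $n$-sets are $n$-sets. A finite subset of $V^*$ is \emph{pointed} if
all its members are negative on a common vector or, equivalently, if $0$ is not in its
convex hull. We call $\Gamma$, and also $\fn=\bigoplus_p\fn_p$, \emph{$n$-tame} if every
$n$-set is pointed.

A system of groups $(M_R)_{R\in\N}$ is \emph{essentially trivial} if each $M_R$ maps
trivially to some $M_{R'}$. A system of spaces is \emph{essentially $k$-connected}
(\emph{$k$-acyclic}) if its systems of homotopy (reduced homology) groups are essentially
trivial up to degree $k$. Suppose that $\Gamma_0$ is of type $F_n$, as witnessed by a
complex $E$, and that $\chi\colon\Gamma_0\to\R$ is a nonzero homomorphism. Choose a
\emph{height function}, that is, a continuous $h\colon E\to\R$ with
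$h(gx)=\chi(g)+h(x)$. Then $[\chi]$ belongs to $\Sigma^n(\Gamma_0)$, respectively
$\Sigma^n(\Gamma_0;\Z)$, if the system of the sets $\{h\ge-R\}$ is essentially
$(n-1)$-connected, respectively $(n-1)$-acyclic \cite{BR88,Ren88}.

\begin{mainthmprec}
Let $\Gamma$ be as above and $n\ge1$.
\begin{enumerate}
\item $\Gamma$ is of type $F_n$ if and only if it is of type $\FP_n$, if and only if it
is $n$-tame.
\item If $\Gamma$ is $n$-tame and $0\ne\chi\in V^*$, then $[\chi]\in\Sigma^n(\Gamma_0)$
if and only if $[\chi]\in\Sigma^n(\Gamma_0;\Z)$, if and only if $\chi$ is not a
nonnegative combination of an $n$-set.
\item $\Gamma$ has finitely many conjugacy classes of finite subgroups $F$. It is of type
$\uF_n$ if and only if it is of type $\uFP_n$, if and only if all centralizers
$C_\Gamma(F)$ are $n$-tame.
\end{enumerate}
\end{mainthmprec}

\begin{rems}
\begin{enumerate}
\item If $\Gamma=\bG(\Z[1/s])$, then $\fn_p=\fu_p$ by strong approximation. Solvable
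$S$-arithmetic groups over a number field $k$ are covered by restriction of scalars. For
them $\fn_p$ is the sum of the Lie algebras of the unipotent radical over the completions
$k_w$ at the inverted places $w\mid p$, regarded as a Lie algebra over $\Q_p$.
\item Being $2$-tame means that $0\notin\cW_2$ and that no segment between two elements
of $\cW_1$ contains $0$. These are Abels's two conditions. From $n=3$ on, weights of
different degrees interact, see Example~\ref{ex:mixed}.
\end{enumerate}
\end{rems}

\begin{exmpl}\label{ex:borel}
Let $\mathbf B$ be a Borel subgroup of a split reductive group over $\Z$, with unipotent
radical $\bU$. Let $s>1$ and $\bU(\Z[1/s])\le\Gamma\le\mathbf B(\Z[1/s])$. Then $\cW_1$
consists of the forms $\nu_p\circ\alpha$ for simple roots $\alpha$ and $p\in S$. By
Kostant's theorem \cite{Kos61} the characters occurring in $H_j(\Lie\bU)$ are the
$\rho-w\rho$ with $w$ of length $j$ in the Weyl group. Each is a positive combination of
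at most $j$ simple roots. Hence $\Gamma$ is of type $F_n$ if and only if every set of at
most $n$ forms $\nu_p\circ\alpha$ is pointed in $V^*$.

For a Chevalley group and $\Gamma=\mathbf B(\Z[1/s])$ these forms are a basis of
$\Hom(\Gamma,\R)=V^*$. Membership in $\Sigma^n$ can be tested on a subgroup of finite
index, so the complement of $\Sigma^n(\Gamma)$ is the $(n-1)$-skeleton of the spherical
simplex that they span. Up to the sign convention for characters, this is Witzel's
conjecture.
\end{exmpl}

\begin{exmpl}\label{ex:witzel}
For a subgroup $L\le\Z^{n+1}$ let $\bG_L$ be the group of upper triangular matrices whose
diagonal satisfies $\prod_id_i^{w_i}=1$ for all $w\in L$. Let $\Gamma=\bG_L(\Z[1/s])$
with $s>1$. Call a partition $\cI$ of $\{1,\dots,n+1\}$ \emph{admissible} if it describes
the common eigenspaces of a group of diagonal matrices in $\bG_L(\Z)$. With $(a_i)$ the
standard basis, consider the vectors $a_i-a_{i'}$ where $i<i'$ are consecutive members of
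a block. Let $e(\cI)\le\infty$ be the least positive number of them that have a positive
combination in $L\otimes\R$. Then $\Gamma$ has classical finiteness length $e(\cI_0)-1$,
where $\cI_0$ is the trivial partition, and Bredon-finiteness length
\[
\min\{e(\cI)\mid\cI\text{ admissible}\}-1 .
\]
Indeed, let $F\le\Gamma$ be finite and let $\eta$ be the projection to the diagonal. The
matrix $u=|F|^{-1}\sum_{f\in F}f\eta(f)^{-1}\in\bU(\Q)$ satisfies $u^{-1}Fu=\eta(F)$, and
$u^{-1}\Gamma u$ is commensurable with $\Gamma$. So $C_\Gamma(F)$ is abstractly
commensurable with $C_\Gamma(\eta(F))$. To that group Example~\ref{ex:borel} applies,
with $V=\bigoplus_{p\in S}L^\perp$ and with the above vectors as simple roots.

In the situation of \cite{Wit13} the vectors of sum zero in $L\otimes\R$ form a line
spanned by a decreasing vector $v$. It is a combination of the $a_i-a_{i'}$ exactly when
it sums to zero on every block. The coefficients are then its partial sums within the
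blocks, and they are positive precisely on the blocks where $v$ does not vanish
identically. So $e(\cI)$ is the essential dimension of \cite{Wit13}. The theorem of that
paper therefore holds over every $\Z[1/s]$ with $s>1$, including $\Z[1/2]$, and with
$\uF_{m-1}$ in place of $\uFP_{m-1}$.
\end{exmpl}

\begin{exmpl}\label{ex:mixed}
Let $\mathfrak m$ be the Lie algebra of strictly upper triangular $4$-by-$4$ matrices
modulo its center, with simple roots $\alpha_1,\alpha_2,\alpha_3$. Their sum $\gamma$
occurs in $H_2(\mathfrak m)$. Let $\Lie\bU=\mathfrak m\oplus\Q$, let the split torus of
rank $3$ act on the second summand by $-3\gamma$, and take $\Z[1/p]$-points. Any three
elements of $\cW_1$ are independent and no $\cW_j$ contains $0$. Nevertheless the
finiteness length is $2$, because $\{\gamma,-3\gamma\}$ is a $3$-set.
\end{exmpl}

The proof runs as follows. The group $N=\exp\fn$ acts on spaces $X_R$ with quotient $V$,
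and $\Gamma_0$ acts on them cocompactly. We study the homology of the Borel construction
of $X_R$ for normal subgroups $I$ of $N$, descending from $I=N$ to $I=1$. It is assembled
from the homology of $\Lie I$ and from that of the corresponding spaces for $N/I$. The
central point is Proposition~\ref{prop:key}: in degrees below the rank of the weights of
$N/I$, the latter homology is annihilated by a product of augmentation ideals of central
subgroups. Tameness ensures that only such degrees contribute, and an argument in the
style of Nakayama's lemma then reduces the claim for $I$ to the claim for larger
subgroups. The passage from spaces to groups is Brown's criterion.

\begin{thm}\label{thm:brown}
Let a group $\Gamma_0$ act rigidly on a contractible CW complex $T$ with cell stabilizers
of type $F_\infty$, and let $(T_R)_{R\in\N}$ be an exhaustion by cocompact subcomplexes.
\begin{enumerate}
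\item $\Gamma_0$ is of type $F_n$ (of type $\FP_n$) if and only if $(T_R)$ is essentially
$(n-1)$-connected (essentially $(n-1)$-acyclic).
\item Let $\Gamma_0$ be of type $F_n$ and let $h\colon T\to\R$ be a height function for
$\chi\ne0$. Then $[\chi]$ lies in $\Sigma^n(\Gamma_0)$ (in $\Sigma^n(\Gamma_0;\Z)$) if
and only if $(T_R\cap\{h\ge-R\})$ is essentially $(n-1)$-connected (essentially
$(n-1)$-acyclic).
\end{enumerate}
\end{thm}

\begin{proof}
The first part is \cite[Theorems~2.2,~3.2]{Bro87}. The second is also well known, and we
recall the argument. Rebuilding the Borel construction \cite[Section~6.1]{Geo08} gives a
free complex $T'$ and an equivariant map $T'\to T$ that is a homotopy equivalence over
every subcomplex, such that the preimages $T'_R$ have cocompact $n$-skeleta. Since $h$
varies boundedly on the cells of $T_R$, we may replace $T$ by $T'$. Now $T'$ is
equivariantly homotopy equivalent to the complex $E$ in the definition of $\Sigma^n$. On
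the $n$-skeleta of $E$ and of each $T'_R$, the equivalences and homotopies have image in
cocompact subcomplexes and change heights by a bounded amount. So in degrees below $n$
one system of superlevel sets is essentially trivial if and only if the other is.
\end{proof}

\section{A substitute for the building}\label{sec:spaces}

Let $Q$ be a cocompact discrete subgroup of a real vector space $V$. By a \emph{graded
Lie algebra} we mean a sum $\fn=\bigoplus_{p\in S}\fn_p$ of finite-dimensional nilpotent
$\Q_p$-Lie algebras with gradings $\fn_p=\bigoplus_\alpha\fn_{p,\alpha}$ by
$\Hom(Q,\Z)\subseteq V^*$. Elements of a single $\fn_{p,\alpha}$ are \emph{homogeneous}.
Subalgebras and ideals of $\fn$ are understood to be sums of subspaces of the
$\fn_{p,\alpha}$, and a \emph{line} is a one-dimensional such subspace. We write
$\wt(\fn)$ for the set of weights and $H_j(\fn)=\bigoplus_pH_j(\fn_p;\Q_p)$. The sets
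$\cW_j$ and tameness make sense for any graded Lie algebra. The groups $N=\exp\fn$,
$I=\exp\ii$ and so on are denoted by the corresponding capital letters.

A subgroup of a nilpotent group that surjects onto the abelianization is the whole group.
Consequently:
\begin{equation}\label{eq:generate}
\parbox{0.8\textwidth}{a family of one-parameter groups $\exp(\Q_py)$ generates, as an
abstract group, the exponential of the Lie algebra generated by the $y$.}
\end{equation}

Fix a common multiple $d$ of the denominators in the Baker--Campbell--Hausdorff formula
up to the class of $\fn$. A \emph{lattice} is a sum
$\Lambda=\bigoplus\Lambda_{p,\alpha}$ of compact open subgroups of the $\fn_{p,\alpha}$
with $[\Lambda,\Lambda]\subseteq d\Lambda$. Intersections with subalgebras and images in
quotients are again lattices. Closing a bounded group under the nilpotent operation
$d^{-1}[\cdot,\cdot]$ gives a bounded group, whence:

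\begin{obs}\label{obs:lattice}
Every bounded subset of $\fn$ lies in a lattice. The lattice can be chosen invariant
under a given bounded group of graded automorphisms.
\end{obs}

For $v\in V$ put
\[
\Lambda_v=\bigoplus_{p,\alpha}p^{\lceil\alpha(v)\rceil}\Lambda_{p,\alpha},\qquad
K_v=\exp\Lambda_v .
\]
As $\lceil a\rceil+\lceil b\rceil\ge\lceil a+b\rceil$, the set $\Lambda_v$ is a lattice
and $K_v$ is a compact open subgroup of $N$. If $x\ne0$ is homogeneous of weight
$\alpha$, then $\{v\mid\exp x\in K_v\}=\{\alpha\le c\}$ for an integer $c$. For arbitrary
$g\in N$ the set $\{v\mid g\in K_v\}$ is an intersection of such sets and hence convex.
For $q\in Q$ let $\delta_q$ be the automorphism that multiplies $\fn_{p,\alpha}$ by
$p^{\alpha(q)}$. Then $\delta_q(K_v)=K_{v+q}$.

Imitating the construction of Bruhat and Tits we set
\[
X(\Lambda)=(N\times V)/\sim,\qquad (g,v)\sim(g',v)\iff g^{-1}g'\in K_v .
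\]
The integral level sets of the nonzero weights and of a basis of $\Hom(Q,\Z)$ cut $V$
into bounded cells. The group $K_v$ is constant on each open cell and can only grow on
passing to a face. We regard $X(\Lambda)$ as the CW complex whose cells over the cell of
$v$ are indexed by $N/K_v$.

Choose lattices $\Lambda^0\subseteq\Lambda^1\subseteq\dots$ with union $\fn$ and write
$K^R_v$ and $X_R$ for the resulting groups and spaces. There are natural maps
$X_R\to X_{R+1}$ over $V$. Every compact subset of $X_R$ is eventually mapped into
$\{1\}\times V$, so the mapping telescope $T$ is contractible. Its initial segment $T_R$
deformation retracts onto $X_R$ over $V$.

We now return to the group $\Gamma_0$ of Section~\ref{sec:precise}. The simple
$Q$-submodules of $\fu_p$ are finite extensions of $\Q_p$ on which $Q$ acts by
multiplication. Sorting them by weight makes $\fu=\bigoplus_p\fu_p$ a graded Lie algebra,
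and the automorphisms $q\delta_q^{-1}$, $q\in Q$, form a bounded group.

\begin{lem}\label{lem:structure}
The set $\fn=\bigoplus_p\fn_p$ is a $\bT$-invariant ideal of $\fu$, and $\fu/\fn$ has no
nonzero weight. The closure of $\Delta$ in $U=\prod_p\bU(\Q_p)$ contains $N$ and is
compact modulo $N$.
\end{lem}

\begin{proof}
By \eqref{eq:generate} the set $\fn_p$ is a Lie algebra. It is normalized by $\Gamma_0$
and hence by $\bG$. The logarithm of $\Delta_p/N_p$ is closed in $\fu_p/\fn_p$ and stable
under multiplication by $\Z_p$. If it were unbounded, it would contain a one-dimensional
subspace by compactness of projective space, contrary to the definition of $\fn_p$. So
$\Delta_p/N_p$ is compact. Each component of an element $g\in U$ is a limit of powers of
$g$, so the closure of $\Delta$ is $\prod_p\Delta_p$.

Let $\mathfrak d_p$ be the span of $\log\Delta$ in $\fu_p$, which is the Lie algebra of
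the Zariski closure of $\Delta$. The quotient of $\bG$ by this closure is abelian, so
$\bT$ acts trivially on $\fu_p/\mathfrak d_p$. In $\mathfrak d_p/\fn_p$ the group
$\Gamma_0$ preserves a bounded spanning set, so all eigenvalues there have valuation
zero.
\end{proof}

\begin{prop}\label{prop:action}
For suitable $\Lambda^R$ the group $\Gamma_0$ acts compatibly on the $X_R$, covering the
translation action of $Q$ on $V$. The actions are rigid and cocompact, and the cell
stabilizers are of type $F_\infty$.
\end{prop}

\begin{proof}
Let $U_0\le U$ correspond to weight zero. By Lemma~\ref{lem:structure} we have $U=NU_0$,
and $\Delta$ is bounded modulo $N$. Moreover $\Gamma_0/\Delta$ is finitely generated and
$Q$ acts boundedly on $U_0$. So Observation~\ref{obs:lattice} gives a $Q$-invariant
compact open subgroup $C\le U_0$ with $\Gamma_0\le NC\rtimes Q$. Choose the $\Lambda^R$
invariant under $C$ and all $q\delta_q^{-1}$, and containing $\log(C\cap N)$. Then
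$C\cap N\le K^R_v$ for all $v$, and
\[
(g'cq).[g,v]=[g'\,(cq)g(cq)^{-1},\,v+q]\qquad(g'\in N,\ c\in C,\ q\in Q)
\]
is a well-defined action.

The stabilizer of a cell has trivial $Q$-component because cells are bounded. It
therefore fixes the cell pointwise and is conjugate to a compact open subgroup $K^R_vC$
of $U$. Its intersection with $\Gamma_0$ is a unipotent group with bounded denominators,
hence finitely generated nilpotent, hence of type $F_\infty$. Since the closure of
$\Delta$ contains $N$, the group $\Delta$ is transitive on the fibers of $X_R\to V$. Thus
$\Gamma_0\backslash X_R=V/Q$ is compact.
\end{proof}

For $\psi\in V^*$ let $V_R=\{\psi\le R\}$ and let $Y_R$ be the preimage of $V_R$ in
$X_R$. We allow $\psi=0$, in which case $Y_R=X_R$. A set $A$ is \emph{$\psi$-pointed} if
$\psi=0$ and $A$ is pointed, or if $\psi\ne0$ and $A\cup\{\psi\}$ is pointed. The next
two sections prove the following.

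\begin{thm}\label{thm:geometric}
Let $\fn$ be a graded Lie algebra and $\psi\in V^*$.
\begin{enumerate}
\item If every $n$-set is $\psi$-pointed, then $(Y_R)$ is essentially $(n-1)$-acyclic.
\item The converse holds if $\psi=0$ or if $\fn$ is $n$-tame.
\item If every $2$-set is $\psi$-pointed, then $(Y_R)$ is essentially $1$-connected.
\end{enumerate}
\end{thm}

Parts (1) and (2) of the Main Theorem follow by applying Theorem~\ref{thm:brown} to the
telescope, with $\psi=0$ and $\psi=-\chi$ respectively. Here we use that the homotopical
and homological notions agree for $n=1$, and that for $n\ge2$ type $F_n$ is the
conjunction of $F_2$ and $\FP_n$ and
$\Sigma^n(\Gamma_0)=\Sigma^2(\Gamma_0)\cap\Sigma^n(\Gamma_0;\Z)$ \cite{Ren88}.

\section{Homology over polyhedra}\label{sec:polyhedra}

Fix a finite set $\Phi\subseteq V^*$ containing $\psi$, the chosen basis of $\Hom(Q,\Z)$,
and the weights of all exterior powers of the $\fn_p$. Subdivide $V$ by the integral
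level sets of the nonzero members of $\Phi$.

A \emph{coefficient system} $\mathcal M$ assigns to each open cell $\sigma$ an abelian
group $\mathcal M_\sigma$, also written $\mathcal M_v$ for $v\in\sigma$, together with
compatible maps $\mathcal M_\sigma\to\mathcal M_\tau$ to the faces $\tau$ of $\sigma$. If
$P$ is a locally closed union of open cells, let $\mathcal M|_P$ agree with $\mathcal M$
on $P$ and vanish elsewhere. This is a subsystem if $P$ is closed and a quotient if $P$
is open. Its cellular chain complex
$C_*(P;\mathcal M)=\bigoplus_{\sigma\subseteq P}\mathcal M_\sigma$ has homology
$H_*(P;\mathcal M)$. Note that for open $P$ and constant coefficients this is the
\emph{relative} homology $H_*(V,V\setminus P)$.

A \emph{polyhedron defined by $A\subseteq\Phi$} is a set
$\bigcap_{\mu\in A}\{\mu>c_\mu\}$ with $c_\mu\in\Z$. We write $\rk A$ for the dimension
of the span of $A$.

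\begin{obs}\label{obs:polyhedron}
If $P$ is defined by $A$ and $H_a(P;\Z)\ne0$, then $a=\rk A$ and $A$ is empty or not
pointed.
\end{obs}

\begin{proof}
Suppose that there is a vector $u$ on which all of $A$ is nonpositive and some $\mu\in A$
is negative. Translation in the direction of $u$ preserves $V\setminus P$ and moves each
compact subset into the half-space $\{\mu\le c_\mu\}$, so $H_*(V,V\setminus P)=0$. If
there is no such $u$, then $P$ is empty or is the product of a linear space and a bounded
open convex set of dimension $\rk A$.
\end{proof}

Fix a lattice $\Lambda$. For a subalgebra $\fg\subseteq\fn$ consider the coefficient
system of $G$-modules
\[
\cF^G_v=\Z[G/G\cap K_v]
\]
and the kernel $\tF^G$ of its augmentation. We omit the superscript if $G=N$. Thus
$H_*(V;\tF)$ is the reduced homology of $X(\Lambda)$, and it is a submodule of
$H_*(V;\cF)$.

\begin{lem}\label{lem:filtration}
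Let $\fg'$ be an ideal of $\fg$ whose quotient is a line of weight $\beta$. Then
$\cF^G/\cF^{G'}$ has an exhaustive increasing filtration, indexed by $\N$, with quotients
of the form $\cF^{G'}|_{\{\beta>c\}}$, $c\in\Z$. This is equivariant for the elements of
$G'$ that are central in $G$.
\end{lem}

\begin{proof}
Identify $G/G'$ with $\Q_p$ so that $G\cap K_v$ has image
$p^{\lceil\beta(v)\rceil}\Z_p$. Choose $g_0=1,g_1,g_2,\ldots\in G$ whose images $t_i$ are
distinct and dense. The subsystems $\sum_{l\le i}g_l\cF^{G'}$ exhaust $\cF^G$. The groups
$g_i\cF^{G'}_v$ and $g_l\cF^{G'}_v$ coincide if $\nu_p(t_i-t_l)\ge\beta(v)$, and
otherwise they are spanned by disjoint sets of cosets. So the $i$th quotient is
$\cF^{G'}|_{\{\beta>c\}}$ with $c=\max_{l<i}\nu_p(t_i-t_l)$.
\end{proof}

Any two subalgebras $\fc\subseteq\fg$ are joined by a chain of steps as in the lemma: add
to $\fc$ the terms of a central series of $\fg$ with one-dimensional factors. Taking
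$\fc=0$ and using Observation~\ref{obs:polyhedron} we get by induction:

\begin{cor}\label{cor:crude}
If $P$ is defined by $A$ and $H_a(P;\cF^G)\ne0$, then $a=\rk A'$ for a set $A'$ with
$A\subseteq A'\subseteq A\cup\wt(\fg)$ that is empty or not pointed. If $\wt(\fg)$ is
pointed, then $H_*(V;\tF^G)=0$.
\end{cor}

For a subgroup $Z$ of the center $Z(N)$ let $J(Z)$ be the ideal of $\Z[Z(N)]$ generated
by the $z-1$, $z\in Z$. In the following proof, the passage to the centralizer of an
almost central element is modeled on the induction step of Kirillov's orbit method
\cite{Kir62}.

\begin{prop}\label{prop:key}
There is an ideal $\fa=\fa(\fn)$ of $\Z[Z(N)]$ that is a finite, possibly empty, product
of ideals $J(Z)$ for central lines $\mathfrak z\subseteq\fn$ and has the following
property. For every lattice and every polyhedron $P$, defined by $A$,
\[
\fa\cdot H_a(P;\cF)=0\qquad\text{whenever}\quad a<\rk(A\cup\wt(\fn)).
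\]
\end{prop}

\begin{proof}
Let $W$ range over the finitely many subspaces spanned by subsets of $\Phi$. Suppose that
$\wt(\fn)\not\subseteq W$. In the last term of the lower central series that has a weight
outside $W$, choose a homogeneous $x\ne0$ of weight $\alpha\notin W$, say $x\in\fn_p$.
All weights of the next term lie in $W$. For homogeneous $u$ of weight $\beta$ this gives
\begin{equation}\label{eq:commute}
[x,u]=0\quad\text{unless }\beta\in-\alpha+W,\qquad
[u,[x,\fn]]=0\quad\text{unless }\beta\in W .
\end{equation}
If $\beta\in W$, then $[x,u]=0$ and so $[u,[x,\fn]]=[x,[u,\fn]]$. Hence $[x,\fn]$ is an
ideal. If it is zero, put $z=x$. Otherwise it contains a nonzero central element
$z=[x,y]$ with $y$ homogeneous, necessarily of weight outside $W$. Let $Z_W=\exp(\Q_pz)$.
We claim that
\[
\fa=\prod_{W\not\supseteq\wt(\fn)}J(Z_W)^2
\]
has the required property.

A $Z(N)$-module $M$ is \emph{smooth} if all its elements have open stabilizers. If $Z'$
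is open in $Z_W$, then $Z_W/Z'$ is divisible and torsion, so its tensor square vanishes.
Thus the square and the cube of the augmentation ideal of $\Z[Z_W/Z']$ agree. It follows
that for smooth $M$
\begin{equation}\label{eq:idempotent}
J(Z_W)\,\fa M=\fa M\qquad\text{and}\qquad\fa^2M=\fa M .
\end{equation}
In particular, among smooth modules the class of those annihilated by $\fa$ is closed
under subquotients, extensions and direct limits.

We prove the following by descending induction on $W$.
\begin{quote}
Let $\fg$ be a subalgebra that contains the center of $\fn$ and all $\fn_{p,\beta}$ with
$\beta\notin W$. Let $P$ be defined by a set that spans $W$, and let
$a<\rk(W\cup\wt(\fn))$. Then $\fa$ annihilates $M=H_a(P;\cF^G)$.
\end{quote}
If $\wt(\fn)\subseteq W$, then $M=0$ by Corollary~\ref{cor:crude}. Otherwise take $x$ and
$\alpha$ as above and put $W'=W+\R\alpha$. The bound on $a$ is the same for $W'$ as for
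$W$. Let $\fc$ be the centralizer of $x$ in $\fg$. It contains $x$ and the center of
$\fn$. By \eqref{eq:commute} it also contains all $\fn_{p,\beta}$ with $\beta\notin W'$,
and the weights of $\fg/\fc$ lie in $-\alpha+W$.

Apply Lemma~\ref{lem:filtration} to a chain from $\fc$ to $\fg$. The homology over $P$ of
each quotient has the form $H_a(P\cap\{\beta>c\};\cF^{G'})$ with $\fc\subseteq\fg'$ and
$\beta\in-\alpha+W$. The polyhedron is defined by a set spanning $W'$, so $\fa$
annihilates this group by induction. Hence $\fa$ annihilates $H_a(P;\cF^G/\cF^C)$, and
$\fa M$ lies in the image $M'$ of $H_a(P;\cF^C)$.

Let $1\ne g\in\exp(\Q_px)$. Since $g$ is central in $C$, multiplication by $g-1$ vanishes
on $\cF^C_v$ whenever $g\in K_v$, that is, on a set $\{\alpha\le c\}$. On
$H_a(P;\cF^C)$ it therefore factors through $H_a(P\cap\{\alpha>c\};\cF^C)$, which $\fa$
annihilates by induction. So $(g-1)\fa M'=0$.

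Since $\fa M=\fa^2M\subseteq\fa M'$, the group $\exp(\Q_px)$ acts trivially on the
$G$-module $\fa M$. So does its normal closure in $G$. This closure contains $Z_W$:
either $z=x$, or $y\in\fg$ and $[\exp tx,\exp y]=\exp tz$. By \eqref{eq:idempotent} we
conclude that $\fa M=J(Z_W)\fa M=0$.
\end{proof}

\section{Classical finiteness properties}\label{sec:classical}

We now let the lattice run through the $\Lambda^R$ and write $\cF_R$ and $\tF_R$
accordingly. Let $\ii$ be an ideal of $\fn$. Objects belonging to $\bn=\fn/\ii$ and to
the images of the lattices carry a bar. Regarding $I$ as an abstract group, form the
hyperhomology groups
\[
M_j(\ii)_R=H_j\bigl(I;C_*(V_R;\tF_R)\bigr).
\]
They form a system $M_j(\ii)$ of $\bar N$-modules, and $M_j(0)_R=\tilde H_j(Y_R)$.

Two systems are \emph{equivalent} if they are isomorphic as ind-objects. This is the case
if they are related by a morphism with essentially trivial kernel and cokernel. A system
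$M$ of $\bar N$-modules is \emph{small} if $\fa(\bn)^eM$ is essentially trivial for some
$e$. Both smallness and essential triviality are preserved by equivalences, subquotients
and extensions.

For $\lambda\in\Phi$ and a prime $p$, which we suppress from the notation, put
\[
(\cE^\lambda_R)_v=\Q_p/p^{\lceil\lambda(v)\rceil-R}\Z_p,\qquad
L_a(\lambda)_R=H_a(V_R;\bF_R\otimes\cE^\lambda_R),
\]
where $\bar N$ acts trivially on $\cE^\lambda_R$. A \emph{flag} of $H_b(\ii)$ is a
filtration by graded $\bar N$-submodules whose quotients are lines with trivial action.
Flags exist by nilpotency.

\begin{lem}\label{lem:assemble}
There is a long exact sequence $\cdots\to M'_j\to M_j(\ii)\to M''_j\to M'_{j-1}\to\cdots$
of systems of $\bar N$-modules with the following properties.
\begin{enumerate}
\item $M''_j$ has a finite filtration with quotients $D\otimes\tilde H_a(\bar Y_R)$, where
$a\le j$ and the $D$ are trivial modules independent of $R$.
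\item There is a spectral sequence $E^2_{a,b}\Rightarrow M'_{a+b-1}$, $a\ge0$, $b\ge1$,
with $E^2_{a,b}$ equivalent to $H_a(V_R;\cB^b_R)$ for certain coefficient systems
$\cB^b_R$. Each flag of $H_b(\ii)$ induces a filtration of $(\cB^b_R)$ in which a line of
weight $\lambda$ gives a quotient equivalent to $(\bF_R\otimes\cE^\lambda_R)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cD_R$ be the kernel of $\cF_R\to\bF_R$. Define $M'_j$ and $M''_j$ like $M_j(\ii)$,
with coefficients $\cD_R$ and $\tF_R/\cD_R$ respectively.

The group $I$ acts trivially on $\tF_R/\cD_R$, whose homology over $V_R$ is
$\tilde H_*(\bar Y_R)$. For $i>0$ the group $H_i(I)$ is a $\Q$-vector space on which $N$
acts nilpotently, as one sees from the Hochschild--Serre spectral sequences along a
series of $I$ that is central in $N$. Now (1) follows from the K\"unneth formula.

Write $I^R_v=I\cap K^R_v$. The module $(\cD_R)_v$ is induced from the $IK^R_v$-module
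$\ker(\Z[I/I^R_v]\to\Z)$. Hence
\[
H_{b-1}(I;(\cD_R)_v)=\Ind_{\bar K^R_v}^{\bar N}H_b(I,I^R_v),
\]
and the spectral sequence of the cell filtration has as $E^2_{a,b}$ the $a$th homology of
$V_R$ with these coefficients. Put $B=H_b(\ii)$. Proposition~\ref{prop:lazard} gives
natural maps $B\to H_b(I,I^R_v)$ with compact open kernels $B^R_v$ and finite cokernels.
Since $\bigcup_RI^R_v=I$, the direct limit of the $H_b(I,I^R_v)$ is zero. So for each $v$
the $B^R_v$ exhaust $B$ and the cokernels are essentially trivial. This is uniform in
$v$, because up to the automorphisms $\delta_q$ there are only finitely many sequences
$(I^R_v)_R$. We may therefore take
$(\cB^b_R)_v=\Ind_{\bar K^R_v}^{\bar N}(B/B^R_v)$.

A flag $(B_i)$ filters this module with quotients $(\bF_R)_v\otimes\Q_p/\ell^R_v$, where
$\ell^R_v$ is the image of $B^R_v\cap B_i$ in $B_i/B_{i-1}\cong\Q_p$. The $\ell^R_v$ are
compact open and exhaust $\Q_p$. Naturality under $\delta_q$ gives
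$\ell^R_{v+q}=p^{\lambda(q)}\ell^R_v$, with $\lambda$ the weight of the line. So the
families $\ell^R_v$ and $p^{\lceil\lambda(v)\rceil-R}\Z_p$ are cofinal in each other,
uniformly in $v$.
\end{proof}

To estimate $L_a(\lambda)$ we use the exact sequence
\[
0\to\bigoplus_{c\in\Z}\Z|_{\{\lambda>c\}}\to\bigoplus_{c\in\Z}\Z|_{\{\lambda>c\}}
\to\cE^\lambda_R\to0
\]
whose maps are given on the standard generators by $e_c\mapsto pe_c-e_{c+1}$ and
$e_c\mapsto p^{c-R}$. It stays exact after tensoring with $\bF_R$. With
$\Theta_a(c)=H_a(V_R\cap\{\lambda>c\};\bF_R)$ we obtain exact sequences
\begin{gather}
\bigoplus\nolimits_c\Theta_a(c)\to L_a(\lambda)_R\to\bigoplus\nolimits_c\Theta_{a-1}(c),
\label{eq:seq1}\\
H_{a+1}(\{\lambda>c,\ \psi>R\};\bF_R)\to\Theta_a(c)\to H_a(\{\lambda>c\};\bF_R).
\label{eq:seq2}
\end{gather}
Similarly, the pair $(\bar X_R,\bar Y_R)$ gives
\begin{equation}\label{eq:seq3}
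H_{a+1}(\{\psi>R\};\bF_R)\to\tilde H_a(\bar Y_R)\to\tilde H_a(\bar X_R).
\end{equation}
The left terms of \eqref{eq:seq2} and \eqref{eq:seq3} vanish if $\psi=0$. Call a finite
set $A\subseteq V^*$ \emph{harmless in degree $a$} if both of the following hold:
\begin{itemize}
\item $A$ is pointed or $a<\rk A$;
\item $\psi=0$, or $A\cup\{\psi\}$ is pointed, or $a+1<\rk(A\cup\{\psi\})$.
\end{itemize}
It is then harmless in all lower degrees. Applying Corollary~\ref{cor:crude} and
Proposition~\ref{prop:key} for $\bn$ to the outer terms of \eqref{eq:seq2} and
\eqref{eq:seq3} we find:

\begin{obs}\label{obs:small}
If $\wt(\bn)$ is harmless in degree $a$, then $(\tilde H_a(\bar Y_R))$ is small. If
$\wt(\bn)\cup\{\lambda\}$ is harmless in degree $a$, then $L_a(\lambda)$ is small.
\end{obs}

Tameness enters through the next two lemmas.

\begin{lem}\label{lem:convex}
If all subsets of $A$ with at most $a+1$ elements are $\psi$-pointed, then $A$ is
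harmless in degree $a$.
\end{lem}

\begin{proof}
If $A$ is not pointed, then by Carath\'eodory's theorem it has a non-pointed subset with
at most $\rk A+1$ elements, so $a<\rk A$. Suppose that $\psi\ne0$ and that
$A\cup\{\psi\}$ is not pointed and has rank $m$. It suffices to find a subset of $A$ with
at most $m$ elements that is not $\psi$-pointed. A minimal non-pointed subset $A_0$ of
$A\cup\{\psi\}$ has at most $m+1$ elements. If $\psi\in A_0$ or $|A_0|\le m$, take
$A_0\setminus\{\psi\}$. Otherwise $A_0$ is the vertex set of an $m$-simplex with $0$ in
its interior, and $-\psi$ is a nonnegative combination of $m$ of the vertices.
\end{proof}

\begin{lem}\label{lem:weights}
Every weight of $H_b(\ii)$, $b\ge1$, is obtained from an element of some $\cW_j$,
$1\le j\le b$, by adding a possibly empty sum of weights of $\bn$.
\end{lem}

\begin{proof}
We work at one prime and use induction on $b$. Since $\bn$ acts nilpotently, every weight
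of $H_b(\ii)$ is a weight $\mu$ of $H_0(\bn;H_b(\ii))$ plus a sum of weights of $\bn$. By
the Hochschild--Serre spectral sequence, $\mu$ occurs in $H_b(\fn)$ or in
$\bigwedge^l\bn\otimes H_{b-l+1}(\ii)$ for some $l\ge2$. In the second case we use
induction if $l\le b$. If $l=b+1$, then $\mu$ is a nonempty sum of weights of $\bn$, hence
of weights of $H_1(\bn)$, and these lie in $\cW_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geometric}(1)]
We first show that $M_j(\ii)$ is small for every ideal $\ii$ and every $j<n$. Let
$A_1\subseteq\cW_1$ be the set of weights of $H_1(\bn)$. By Lemma~\ref{lem:convex} it is
harmless in degree $n-1$. The set $\wt(\bn)$ has the same span and consists of nonempty
sums of elements of $A_1$, so it is harmless as well. Hence $M''_j$ is small.

Let $\lambda$ be a weight of $H_b(\ii)$ with $1\le b\le n$, and let $\lambda'$ be the
element of $\cW_1\cup\dots\cup\cW_b$ given by Lemma~\ref{lem:weights}. Nonempty subsets of
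$A_1\cup\{\lambda'\}$ with at most $n-b+1$ elements are $n$-sets, so
$A_1\cup\{\lambda'\}$ is harmless in degree $n-b$. As before, this passes to
$\wt(\bn)\cup\{\lambda\}$. By Observation~\ref{obs:small} and Lemma~\ref{lem:assemble}
the systems $E^2_{a,b}$ with $a+b\le n$ are small. Hence so are $M'_j$ and $M_j(\ii)$.

We now show that $M=M_j(\ii)$ is essentially trivial for $j<n$, by descending induction on
$\ii$ and, for fixed $\ii$, ascending induction on $j$. Let $\mathfrak z=\ii'/\ii$ be a
central line of $\bn$. In the spectral sequence
\[
H_l(Z;M_i(\ii))\Rightarrow M_{l+i}(\ii')
\]
the rows $i<j$ and the abutment in degree $j$ are essentially trivial by induction. So
$H_0(Z;M)=M/J(Z)M$ is essentially trivial: each $M_R$ maps into $J(Z)M_{R'}$ for some
$R'$. A power of $\fa(\bn)$ is a finite product of such ideals $J(Z)$. By iteration, each
$M_R$ maps into $\fa(\bn)^eM_{R'}$ for any given $e$ and suitable $R'$. Since $M$ is
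small, it is essentially trivial. The case $\ii=0$ is the assertion.
\end{proof}

For the converse we choose $\ii$ so that $\bar X_R$ is essentially a product of trees, as
in the metabelian case \cite{Abg86}.

\begin{proof}[Proof of Theorem~\ref{thm:geometric}(2)]
Take an $n$-set that is not $\psi$-pointed and is minimal with this property. If
$\psi\ne0$, it is pointed by hypothesis. In either case we get a relation
\begin{equation}\label{eq:relation}
\lambda+t_1\alpha_1+\dots+t_k\alpha_k+t\psi=0,\qquad t_i,t>0,
\end{equation}
with $\lambda\in\cW_j$, $\alpha_i\in\cW_1$ and $j+k\le n$. By minimality the $\alpha_i$,
together with $\psi$ if it is nonzero, are linearly independent. Choose $\ii$ so that
$\bn=\bigoplus_{i=1}^k\Q_{p_i}x_i$ is abelian with $x_i$ of weight $\alpha_i$, and scale
the $x_i$ so that $\bar\Lambda^0=\bigoplus\Z_{p_i}x_i$. If $(Y_R)$ were essentially
$(n-1)$-acyclic, the spectral sequence
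$H_l(I;\tilde H_i(Y_R))\Rightarrow M_{l+i}(\ii)_R$ would make $M_l(\ii)$ essentially
trivial for $l<n$. We show that this fails. By Corollary~\ref{cor:crude} and
\eqref{eq:seq3} the $\bar Y_R$ are acyclic, so $M_l(\ii)=M'_l$ for all $l$.

By the Hochschild--Serre spectral sequence, $\lambda$ occurs in
$\bigwedge^{j-b}\bn_p\otimes H_b(\ii_p)$ for some $p$ and some $b\le j$. We have $b\ge1$,
since otherwise \eqref{eq:relation} would contradict independence. Thus $\lambda$ is a
weight $\mu$ of $H_0(\bn_p;H_b(\ii_p))$ plus a sum of some $\alpha_i$. After increasing
the $t_i$, the relation \eqref{eq:relation} holds with $\mu$ in place of $\lambda$.
Moreover $H_b(\ii)$ has a flag whose top quotient has weight $\mu$.

For every $\mu'\in\Phi$ the system $L_a(\mu')$ is small if $a<k$, by
Observation~\ref{obs:small} and independence. It vanishes if $a\ge k+2$: non-pointed sets
are linearly dependent, so Corollary~\ref{cor:crude} and \eqref{eq:seq2} give
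$\Theta_a(c)=0$ for $a>k$. Hence all differentials into or out of position $(k,b)$ of the
spectral sequence of Lemma~\ref{lem:assemble} have small source or small target,
respectively. Also, up to equivalence, $E^2_{k,b}$ maps to $L_k(\mu)$ with small cokernel.
So if $L_k(\mu)$ is not small, then neither is $M'_{k+b-1}$, and we are done because
$k+b-1<n$.

For an integer $c>0$ put $g_i=\exp(p_i^{-c}x_i)$ and
\[
\xi=\prod_i(g_i-1)\otimes p^{-c}\in\Z[\bar N]\otimes\Q_p .
\]
The image of $\xi$ in $\bF_0\otimes\cE^\mu_0$ vanishes outside
$P=\{\mu>-c\}\cap\bigcap_i\{\alpha_i>-c\}$. So $\xi$ defines a morphism
$\Z|_P\to\bF_0\otimes\cE^\mu_0$. The subspace $V'=\ker\psi$ lies in $V_0$, and by the
relation $V'\cap P$ is the preimage of an open simplex under the surjection
$(\alpha_i)_i\colon V'\to\R^k$. Let $\zeta\in L_k(\mu)_0$ be the image of a generator of
$H_k(V'\cap P;\Z)\cong\Z$.

Fix $e$ and $R$, and let $P'=\bigcap_i\{0<\alpha_i<1\}$. On $V_R\cap P'$ the group
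$\bar K^R_v$ is a constant group $K'$, and $\mu$ is bounded below by the relation. Hence
there is a $c'$, independent of $c$, such that $\bF_R\otimes\cE^\mu_R$ projects over
$V_R\cap P'$ onto the constant system $D=\Z[\bar N/K']\otimes\Q_p/p^{-c'}\Z_p$. By
independence we obtain an equivariant map
\[
L_k(\mu)_R\to H_k(V_R\cap P';D)\cong D .
\]
For large $c$ we have $V'\cap P'\subseteq P$, and then $\zeta$ is taken to $\pm\xi$. So
$\prod_i(g_i-1)^e\zeta$ is taken to $\pm\prod_i(g_i-1)^{e+1}\otimes p^{-c}$. This is
nonzero once $c>c'$ and each $g_i$ has order greater than $e+1$ modulo $K'$.

The only lines in $\bn$ are the $\Q_{p_i}x_i$. Any given power of $\fa(\bn)$ therefore
contains $\prod_i(g_i-1)^e$ for some $e$ independent of $c$. As $R$ was arbitrary,
$L_k(\mu)$ is not small.
\end{proof}

It remains to treat fundamental groups. The idea of amalgamating contracting subgroups is
due to Abels \cite{Abe87}. For $\psi=0$ the next lemma is a weak form of the nilpotency of
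his amalgam, see also \cite{CT17}. Call $u\in V$ a \emph{direction} if $\psi=0$ or
$\psi(u)<0$, and let $N(u)$ be the exponential of the sum of the $\fn_{p,\alpha}$ with
$\alpha(u)<0$. A weight is \emph{good} if it is negative on some direction, that is, if
it does not lie in $-\R_{\ge0}\psi$.

\begin{lem}\label{lem:solvable}
Suppose that all subsets of $\cW_1$ with at most two elements are $\psi$-pointed. Let a
group $\Pi$ be generated by the images of homomorphisms $N(u)\to\Pi$, one for each
direction, that agree on intersections. Then $\Pi$ is solvable, of derived length bounded
in terms of $\fn$.
\end{lem}

\begin{proof}
We use induction on the dimension and assume $\fn\ne0$. For homogeneous $y$ of good weight
let $\langle y\rangle\in\Pi$ be the image of $\exp y$. These elements generate $\Pi$ by
\eqref{eq:generate}. In the last term of the lower central series that has a good weight,
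choose a homogeneous $0\ne x\in\fn_p$ of good weight $\alpha$. Let $W$ be the span of
$\alpha$ and $\psi$. All weights outside $W$ are good. Let $\Pi_W$ be generated by the
$\langle y\rangle$ with $y$ of weight outside $W$.

Let $y$ have weight $\beta\notin W$ and let $y'$ have good weight $\gamma\in W$. Choose a
direction $u_0$ with $\gamma(u_0)<0$ and a vector $u_1\in W^\perp$ with $\beta(u_1)<0$.
For large $t$ both weights are negative on the direction $u=u_0+tu_1$. The conjugate of
$\exp y$ by $\exp y'$ in $N(u)$ is a product of exponentials of homogeneous elements whose
weights are negative on $u$ and on $u_1$. Hence $\Pi_W$ is normal. If $y'\in\Q_px$, then
$[y,y']=0$ by the choice of $x$, so $\langle y'\rangle$ centralizes $\Pi_W$.

Next we show that $\Pi/\Pi_W$ is nilpotent. By Lemma~\ref{lem:convex} the set
$\cW_1\cap W$ is harmless in degree $1$. Since $\dim W\le2$, and $\dim W=1$ if $\psi=0$,
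it is negative on some direction $u$. So is every weight of $\fn/\ii$, where $\ii$ is the
ideal generated by the weight spaces outside $W$. Thus if $\gamma\in W$ is good and
$\gamma(u)\ge0$, the weight spaces of $\gamma$ lie in $\ii$. They are then spanned by
brackets $[y,y']$ of elements of weights $\beta,\beta'\notin W$, because such brackets
and the weight spaces outside $W$ already span an ideal.

Take a direction $u_0$ with $\gamma(u_0)<0$. Adding a vector of $W^\perp$ gives a
direction $u'$ with $\beta(u')=\beta'(u')=\gamma(u_0)/2$. By \eqref{eq:generate}, applied
in $N(u')$, all $\langle t[y,y']\rangle$ lie in $\Pi_W$. By \eqref{eq:generate}, applied
in $N(u_0)$, so does $\langle w\rangle$ for every $w$ of weight $\gamma$. Therefore
$\Pi/\Pi_W$ is a quotient of $N(u)$.

The centralizer $\Pi'$ of $\Pi_W$ is normal in $\Pi$ and is an extension of the center of
$\Pi_W$ by a subgroup of $\Pi/\Pi_W$. So it is solvable of bounded derived length. The
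ideal $\mathfrak j$ generated by $x$ is the sum of $\Q_px$ and of spaces whose weights are
not good. Hence $\Pi/\Pi'$ satisfies the hypothesis of the lemma for $\fn/\mathfrak j$,
and induction applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geometric}(3)]
Let $\tilde N_R$ be the colimit of the groups $K^R_v$ over the cells of $V_R$. If the
convex set $\{v\in V_R\mid g\in K^R_v\}$ is nonempty, then $g\in N$ has a well-defined
lift to $\tilde N_R$. For a direction $u$, each finite subset of $N(u)$ lies in $K^R_{tu}$
for large $t$. So the lifts define compatible homomorphisms $N(u)\to\tilde N_R$. By
Lemma~\ref{lem:solvable} they generate a solvable subgroup $\Pi_R$ whose derived length is
at most some $l$ independent of $R$. As $\cW_1$ consists of good weights, $\Pi_R$ maps
onto $N$. Since $V_R$ is a simply connected strict fundamental domain for $N$ on $Y_R$, it
follows that $Y_R$ is connected and $\pi_1(Y_R)=\ker(\tilde N_R\to N)$
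\cite[Chapter~II.12]{BH99}.

We claim that $\tilde N_R$ maps into $\Pi_{R'}$ for large $R'$. By induction along a
central series, $K^R_v$ is generated by the $\exp y$ with $y\in\Lambda^R_v$ homogeneous.
Those of good weight lift to $\Pi_R$. The other weights are bounded below on $V_R$, so the
remaining generators, for all $v\in V_R$, lie in one compact set $\Omega\subseteq N$. Let
$G_{R'}\le K^{R'}_0$ be generated by the $\exp y$ with $y\in\Lambda^{R'}$ homogeneous of
good weight. These groups are $\sigma$-compact and exhaust $N$. By Baire's theorem they
are eventually open, and so they eventually contain $\Omega$. The lift of $G_{R'}$ lies in
$\Pi_{R'}$, which proves the claim.

So the $l$th derived subgroups of the $\pi_1(Y_R)$ form an essentially trivial system. By
part (1) of the theorem each $\pi_1(Y_R)$ maps into the commutator subgroup of some
$\pi_1(Y_{R'})$. Applying this $l$ times shows that $(\pi_1(Y_R))$ is essentially trivial.
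\end{proof}

\section{Bredon-finiteness properties}\label{sec:bredon}

We return to the notation of Section~\ref{sec:precise}. The following facts are known,
compare \cite{KMN11}.

\begin{lem}\label{lem:finite}
The group $\Gamma$ has finitely many conjugacy classes of finite subgroups. If
$F\le\Gamma$ is finite, the image of $C_{\Gamma_0}(F)$ in $Q$ has finite index in $Q^F$.
\end{lem}

\begin{proof}
The upper central series of $\Delta$, followed by $\Gamma_0$, is a series of normal
subgroups of $\Gamma$ whose factors $A$ are torsion free abelian of finite rank. If a
finite group $F$ acts on such an $A$, then $H^1(F;A)$ has finite rank and finite exponent
and is thus finite. The finite subgroups of an extension with kernel $A$ that map onto a
given finite group $F$ are, if they exist, classified up to $A$-conjugacy by $H^1(F;A)$.
Likewise, for an extension with $F$-action, the index of the image of the fixed points in
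the fixed points of the quotient is at most $|H^1(F;A)|$. Both claims follow by induction
along the series.
\end{proof}

\begin{proof}[Proof of part (3) of the Main Theorem]
A group is of type $\uFP_n$ if and only if it has finitely many conjugacy classes of
finite subgroups and their centralizers are of type $\FP_n$ \cite[Lemma~3.1]{KMN09}. The
centralizers in $\Gamma$ are virtually solvable subgroups of $\GL_r(\Z[1/s])$, so part (1)
applies to them. It remains to see that $\Gamma$ is of type $\uF_n$ if they are all of
type $F_n$. For this we follow L\"uck's argument for $n=\infty$ \cite{Luc00}.

Start with $Y=\emptyset$ and run through the conjugacy classes of finite subgroups $F$ by
decreasing order. Suppose that $Y$ has finite stabilizers and cocompact $n$-skeleton. Then
the same holds for the action of $W=N_\Gamma(F)/F$ on $Y^F$. The group $W$ is of type
$F_n$, so it acts freely on a contractible complex $E$ with cocompact $n$-skeleton. As
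finite groups are of type $F_\infty$, the complex $E\times Y^F$ is equivariantly homotopy
equivalent to a free $W$-complex $E'$ with cocompact $n$-skeleton. Replace $Y$ by the
double mapping cylinder of
\[
Y\longleftarrow\Gamma\times_{N_\Gamma(F)}E'\longrightarrow\Gamma\times_{N_\Gamma(F)}E .
\]
Its $F$-fixed set is the double mapping cylinder of $Y^F\leftarrow E'\to E$, which is
contractible. The fixed sets of the groups treated earlier do not change. After finitely
many steps we have the required complex.
\end{proof}

Example~\ref{ex:witzel} shows that the two finiteness lengths can be arbitrarily far
apart. The gap is nevertheless controlled by the nilpotency class and by the torsion. The
following bound was conjectured in \cite[Section~5]{KMN11} for solvable groups of finite
Pr\"ufer rank, and proved there for $m\le2$.

\begin{cor}
Let $\Gamma\le\GL_r(\Z[1/s])$ be virtually solvable of type $\FP_n$. Let $c\ge1$ bound
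the nilpotency class of $[\Gamma_0,\Gamma_0]$ and let $f$ bound the orders of finite
subgroups. Then $\Gamma$ is of type $\uF_m$ for $m=\lfloor n/(cf)\rfloor$.
\end{cor}

\begin{proof}
For $m=0$ the construction above applies, so let $m\ge1$. Since $0\notin\cW_1$, the algebra
$\fn$ is generated by nonzero weight spaces. It thus lies in the Lie algebra of
$[\bG,\bG]$ and has class at most $c$. Let $F\le\Gamma$ be finite. By
Lemma~\ref{lem:finite} the vector space attached to $C_\Gamma(F)$ is $V^F$, and its Lie
algebra is contained in $\fn$. If $C_\Gamma(F)$ is not $m$-tame, then a positive
combination of at most $m$ weights of $\fn$, and hence of at most $mc$ elements of
$\cW_1$, vanishes on $V^F$. Averaging over $F$, which permutes $\cW_1$, gives a vanishing
positive combination of at most $mcf\le n$ elements of $\cW_1$. This contradicts
$n$-tameness.
\end{proof}

\appendix

\section{Relative homology of $p$-adic nilpotent groups}\label{sec:lazard}

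Let $\ii$ be a graded Lie algebra and let $K=\prod_pK_p$ be a compact open subgroup of
$I=\prod_pI_p$. By $H_*(I,K)$ we mean the integral homology of the pair of abstract
groups.

\begin{prop}\label{prop:lazard}
For $b\ge1$ there is a homomorphism $H_b(\ii)\to H_b(I,K)$ with compact open kernel and
finite cokernel. It is natural with respect to inclusions $K\le K'$ and to continuous
automorphisms of $I$.
\end{prop}

\begin{proof}
We use two facts about localization of nilpotent groups \cite{HMR75}. A uniquely
$p$-divisible nilpotent group has uniquely $p$-divisible reduced homology, and the
inclusion of a torsion free nilpotent group into its rationalization is an isomorphism on
rational homology. The group $I$ is uniquely divisible and every element has a power in
$K$, so it is the rationalization of $K$. Thus $H_*(I,K;\Q)=0$ and
$\tilde H_*(I;\Q/\Z)=0$. Moreover $K_p$ is uniquely divisible by all primes other than
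$p$. We obtain natural isomorphisms
\[
H_b(I,K)\cong H_{b+1}(I,K;\Q/\Z)\cong H_b(K;\Q/\Z)
\cong\bigoplus_{p\in S}\varinjlim_kH_b(K_p;\Z/p^k).
\]
The Pontryagin dual of the $p$th summand is $A_p=\varprojlim_kH^b(K_p;\Z/p^k)$.

The abstract and the continuous cohomology of $K_p$ with coefficients $\Z/p^k$ agree.
Indeed, for the group $\Z_p$ both agree with the cohomology of $\Z$, because $\Z_p/\Z$ is
uniquely $p$-divisible. In general $K_p$ has a central series with factors $\Z_p$, and one
compares Hochschild--Serre spectral sequences. So $A_p$ is the continuous cohomology
$H^b_{\mathrm{cts}}(K_p;\Z_p)$, a finitely generated $\Z_p$-module.

Lazard's theorem \cite[V.2.4.10]{Laz65} identifies the continuous $\Q_p$-cohomology of a
compact $p$-adic Lie group naturally with the invariants in the cohomology of its Lie
algebra. Here $K_p$ acts trivially on $H^b(\ii_p;\Q_p)$, as it acts by exponentials of
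inner derivations. So there is a natural map $A_p\to H^b(\ii_p;\Q_p)$ with finite kernel
and compact open image. The sum of the Pontryagin duals of these maps is the required
homomorphism.
\end{proof}

\end{document}
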